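\documentclass[12pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}
\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}

\def \Z{{\mathbb Z}}
\def \Q{{\mathbb Q}}
\def \F{{\mathbb F}}
\def \OO{{\cal O}}
\def \VV{{\cal V}}
\def \YY{{\cal Y}}
\def \GG{{\cal G}}
\def \TT{{\cal T}}
\def \Witt{{\bf W}}
\def \ord{{\rm ord}}

\begin{document}

\title{Existence of algebraic points with large orbits for a non-invertible
rational self-map}
\author{Claude}
\date{Autonomous unpublished manuscript}



\maketitle

Let $f$ be a dominant rational self-map of a smooth projective variety $X$ of
dimension $d$, both defined over a number field $K$. Write $r$ for the dimension
of the Zariski closure of the orbit of a very general complex point. By
\cite{AC}, the field of $f$-invariant rational functions has transcendence
degree $d-r$. One expects that some {\it algebraic} point also has an orbit
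closure of dimension $r$. For $r=d$ this is the Zariski dense orbit conjecture
\cite{MS}.

Amerik \cite{A} proved that there is always an algebraic point with orbit
closure of dimension at least $\min(r,1)$. The conjecture has since been
established for endomorphisms of abelian varieties \cite{GS} and of projective
surfaces \cite{X1}, \cite{JXZ}, among other cases. For rational maps of
arbitrary varieties, the known results depend on the dynamical degrees
$\lambda_0=1,\lambda_1,\dots,\lambda_d$ of $f$. Following \cite{MW}, Matsuzawa
and Xie \cite{MX} found algebraic points whose heights grow at a rate close to
$\lambda_1$. For a birational map with $\lambda_1>1$ this gives an orbit closure
of dimension at least two, and they deduced the conjecture for birational maps
with $\lambda_3<\lambda_1$.

In this note we raise Amerik's bound for all maps which are not birational. Let
$\delta=\lambda_d$ be the degree of $f$, and put
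$$s=\min\{i:\ \lambda_i\geq \delta\}.$$
We show (Theorem \ref{main}) that {\it some algebraic point has an orbit closure
of dimension at least} $\min(r,s+1)$. The number $s$ is zero exactly when $f$ is
birational, and the statement is then the one of \cite{A}. As a consequence,
{\it the Zariski dense orbit conjecture holds, in any dimension, whenever}
$\lambda_{d-3}<\lambda_d$. We do not reach the expected dimension $r$ in
general, and we obtain nothing new for birational maps.

The lower bound $s$ is easy. By Hilbert's irreducibility theorem, there are
orbit closures on which $f$ keeps its full degree; a closely related argument
appears in \cite{HK}. The work lies in passing from $s$ to $s+1$. If $f$ is the
product of a polarized endomorphism and a birational map with $\lambda_1=1$, this
step is Amerik's theorem for the second factor. In general no fibration is given,
and we must show that $s$-dimensional orbit closures through too many algebraic
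points have bounded degree. We prove that they form a $p$-adic family with
uniform bounds, and apply the determinant method of \cite{BP}, \cite{HB} to the
fibers of $f^n$.

\

We use two results from dynamics. The first is the $p$-adic neighbourhood of
\cite{A}, which rests on \cite{BGT}; see also \cite{P} and \cite{X1}, Section 3.

\begin{theo}\label{nbhd} Let $V\subset X$ be a dense open set on which $f$ is
regular and \'etale. There are a prime $p_0$, a $p_0$-adic field $k_0\supset K$,
an integer $N\geq1$ and a non-empty open set $U\subset V(k_0)$ with the following
properties. The orbits of the points of $U$ stay in $V$, the map $f^N$ is a
bijection of $U$, and for $x\in U$ the coordinates of $f^{Nn}(x)$, $n\in\Z$, are
power series in $n$ converging on $\Z_p$.
\end{theo}

In particular, a hypersurface contains $f^{Nn}(x)$ either for all $n\in \Z$ or
for finitely many $n$.

\begin{theo}\label{repelling} (\cite{G}; \cite{DNT}, Theorem 1.1) Let $g$ be a
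dominant rational self-map of a complex projective manifold, whose degree
$\delta$ exceeds its other dynamical degrees. Then $g$ has $(1+o(1))\delta^n$
repelling periodic points of period dividing $n$.
\end{theo}

Here $g$ is regular along a repelling cycle, and all multipliers of the cycle
have absolute value greater than one.

Fix a projective embedding of $X$, with hyperplane class $L$ and Weil height $h$.
For a dominant rational self-map $g$ of an $e$-dimensional subvariety, put
$\deg_i(g)=(g^*L)^i\cdot L^{e-i}$, computed on the graph. The numbers
$\lambda_i(g)=\lim\deg_i(g^n)^{1/n}$ are birational invariants and form a
log-concave sequence \cite{D}. Recall also Siu's inequality: if $A$ and $B$ are
nef classes in dimension $e$ and $A^e>eA^{e-1}\cdot B$, then $A-B$ is big.

\begin{lemm}\label{bezout} Let $W$ be an irreducible projective variety of
dimension $e\geq1$ and let $g$ be a dominant rational self-map of $W$.

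(1) If $g=f|_W$ and $W$ is a component of the zero set in $X$ of some forms of
degree $T$, then $\deg_i(g^n)\leq T^{d-e}\deg_i(f^n)$. In particular
$\lambda_i(g)\leq\lambda_i$.

(2) In any characteristic, a hypersurface of degree $T$ not containing $W$
passes through at most $T\deg_{e-1}(g)$ points of any one fiber of $g$ at which
$g$ is regular and quasi-finite.
\end{lemm}

{\it Proof:} If divisors belong to globally generated line bundles, the number of
isolated points of their intersection is at most their intersection number
(\cite{F}, 12.2). For (1), apply this on the graph of $f^n$ to $d-e$ general
combinations of the given forms, $i$ general hyperplanes in the target and $e-i$
in the source. For (2), apply it on the graph of $g$ to the hypersurface and
$e-1$ general hyperplanes through the image of the fiber.

\begin{lemm}\label{hilbert} Let $Y'\to Y$ be a dominant generically finite map of
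smooth geometrically irreducible $K$-varieties of positive dimension. Let $k_i$
be finite extensions of the completions of $K$ at finitely many distinct primes,
and let $U_i\subset Y(k_i)$ be non-empty open sets. Then there is a Zariski dense
set of points $y\in Y(\bar\Q)$ of bounded degree, such that $y$ has a conjugate in
each $U_i$ and the fiber of $Y'$ over $y$ is irreducible over $K(y)$.
\end{lemm}

{\it Proof} (compare \cite{X1}, Section 3): Enlarge $K$ so that the $k_i$ are
among its completions, and choose an \'etale map from an open part of $Y$ to an
affine space. By Hilbert's irreducibility theorem with weak approximation
\cite{E}, a Zariski dense set of $K$-points of the affine space lie in the images
of all the $U_i$ and have irreducible fiber in $Y'$. Take the points of $Y$ above
them.

\medskip

From now on $\delta\geq2$, so that $s\geq1$ and $\lambda_i<\delta$ for $i<s$. Call
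an irreducible subvariety $W\subset X$ {\it full} if $f$ fixes its generic point,
is \'etale there, and restricts to a map of degree $\delta$ on $W$. On any open
set where $f$ is \'etale we then have $f^{-1}(W)=W$: each component of $f^{-1}(W)$
dominates $W$, and $W$ itself uses up the whole degree.

\begin{prop}\label{full} In the setting of Theorem \ref{nbhd}, let $x\in U$ be an
algebraic point over which $f^N$ is finite \'etale, with fiber irreducible over
$K(x)$. Then the closure $W_x$ of the $f^N$-orbit of $x$ is full for $f^N$, is
smooth at $x$, and has dimension at least $s$.
\end{prop}

{\it Proof:} By Theorem \ref{nbhd}, $W_x$ is geometrically irreducible and
contains one preimage of $x$ under $f^N$. As it is defined over $K(x)$, it
contains all $\delta^N$ of them. The dimension of the tangent space to $W_x$
cannot decrease along the orbit of $x$, since $f$ is \'etale there. This orbit is
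dense in $W_x$, so $x$ is a smooth point. It follows that $f^N|_{W_x}$ has degree
$\delta^N$. Lemma \ref{bezout} now gives $\delta\leq\lambda_{\dim W_x}$.

\medskip

Until Theorem \ref{main} we assume that $s<d$ and that this bound is never
exceeded. More precisely, we assume the following for some dense open set $V$, on
which $f$ may be taken to be \'etale:

\smallskip

\noindent (H) {\it If the orbit of an algebraic point stays in $V$, and the
closure of its $f^N$-orbit is full for $f^N$ for some $N$, then this closure has
dimension $s$.}

\smallskip

\noindent Our goal is to deduce that $r=s$. We are free to enlarge $K$, to shrink
$V$, and to {\it pass to an iterate}, which means replacing $f$ by $f^N$ and $V$ by
$V\cap f^{-1}V\cap\dots\cap f^{-(N-1)}V$. The first step runs the argument of
\cite{MX} backwards in time.

\begin{prop}\label{nocontraction} One has $\lambda_{d-1}\leq\delta$.
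\end{prop}

{\it Proof:} Suppose not. The ratios $\mu_i=\lambda_i/\lambda_{i-1}$ are
non-increasing, so $\mu_i\geq1>\mu_{i+1}$ for some $i$. Put $L_n=f^{n*}L$ and
$c=\mu_i\mu_{i+1}$. For any $0<\zeta<1$ and large $m$, the class
$$L_{2m}+c^mL-(\zeta\mu_i)^mL_m$$
is big. This is an inequality of Xie \cite{X2}, and we recall its proof. Put
$A=L_{2m}+c^mL$. Then $A^d\geq c^{m(d-i)}\deg_i(f^{2m})$, while the version of
Siu's inequality in higher codimension \cite{D} gives
$$A^{d-1}\cdot L_m\leq C\sum_j c^{m(d-1-j)}\deg_j(f^m)\deg_{j+1}(f^m).$$
The largest of the numbers $c^{d-1-j}\lambda_j\lambda_{j+1}$ is
$c^{d-i}\lambda_i^2/\mu_i$, so Siu's inequality applies.

Take $\zeta^4>\mu_{i+1}$, $a=(\zeta^2\mu_i)^m$ and $b=(\zeta^{-2}\mu_{i+1})^m$. For
large $m$ we have $a+b\leq(\zeta\mu_i)^m$. After passing to $f^m$ and shrinking
$V$, we get $b<1$, $a>\delta/\lambda_{d-1}$ and
\begin{equation}\label{recursion}
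h\circ f^2-(a+b)\,h\circ f+ab\,h\geq -C\quad\mbox{on }V(\bar\Q).
\end{equation}
Let $U$ and $N$ be as in Theorem \ref{nbhd}. Choose a multiple $n$ of $N$ with
$\delta^nL^d<a^n\deg_{d-1}(f^n)$. Let $Y$ be the strict preimage under $f^n$ of a
general linear curve section of $X$ meeting $U$. Then $Y$ meets $U$, and both $Y$
and its strict preimage under $f^N$ are irreducible by Bertini's theorem. By Lemma
\ref{hilbert} and Northcott's theorem, there are points $y\in Y\cap U$ of
arbitrarily large height to which Proposition \ref{full} applies. Write $y_j$,
$j\in\Z$, for the two-sided $f$-orbit of $y$ given by Theorem \ref{nbhd}, and put
$u_j=a\,h(y_j)-h(y_{j+1})$.

As $h(y)\to\infty$, the ratio $h(y_n)/h(y)$ tends to
$$\frac{L_n\cdot Y}{L\cdot Y}=\frac{\delta^nL^d}{\deg_{d-1}(f^n)}<a^n.$$
So we can choose $y$ with $u_j>C/(1-b)$ for some $0\leq j<n$. Inequality
(\ref{recursion}) says that $bu_{j-1}\geq u_j-C$ for all $j$. Hence
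$h(y_j)\to\infty$ as $j\to-\infty$.

On the other hand $\dim W_y=s$ by (H), and $g=f^N|_{W_y}$ satisfies
$\lambda_{s-1}(g)<\lambda_s(g)$. By Siu's inequality, $g^{l*}L-2L$ is big for some
$l$. Thus $h\circ g^l\geq2h-C'$ outside a proper closed subset of $W_y$, and this
subset contains only finitely many of the points $y_{Nj}$. So $h(y_{-Nlj})$ stays
bounded as $j\to\infty$, a contradiction.

\medskip

We can now control the heights of preimages. On a birational model of $X$ over
which the graph of $f^m$ becomes finite and flat, the norm of $L$ is a nef class of
degree $\deg_{d-1}(f^m)$. Its height at a general point $x$ is
$\sum_{f^m(y)=x}h(y)+O(1)$. By Siu's inequality, this sum is at most
$(d+1)\deg_{d-1}(f^m)h(x)+O(1)$ on a dense open set. Put
$$\Sigma_n(x)=\{y:\ y,f(y),\dots,f^n(y)\in V,\ \ f^n(y)=x\}.$$
Pass to an iterate, shrink $V$ and add a positive constant to $h$. By Proposition
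\ref{nocontraction}, we may then assume that for some $\eta>1$
\begin{equation}\label{heights}
\sum_{y\in\Sigma_n(x)}h(y)\leq(\delta\eta)^nh(x)\ \mbox{ for all }x,n,
\qquad \eta^{d^2}\lambda_{s-1}<\delta.
\end{equation}
This persists when we shrink $V$, and when we pass to $f^N$ and replace $\eta$ by
$\eta^N$.

Apply Theorem \ref{nbhd} once more and pass to $f^N$. Let $\GG$ be the set of all
conjugates of the points $x$ of Proposition \ref{full}. By (H), each $x\in\GG$ is
a smooth point of a full subvariety $W_x$ of dimension $s$, defined over $K(x)$.
By Lemma \ref{hilbert}, $\GG$ is dense in $X(k)$ for every $p$-adic field
$k\supset K$ with $p\neq p_0$.

Fix one of these subvarieties, $W_0$, and write $g=f|_{W_0}$. We can choose $W_0$
and shrink $V$ so that $f$ is finite \'etale over $V$ and $W_0\cap V$ is smooth and
non-empty. For a large prime $p$, let $\OO=\Witt(\bar\F_p)$ be the ring of Witt
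vectors, embed $K$ in its fraction field, and denote reduction modulo $p$ by a
bar. Then $\bar W_0$ is irreducible and $\bar g$ is separable of degree $\delta$.
Also $\deg_i(\bar g^n)\leq\deg_i(g^n)$ for all $n$, because the graph of $\bar g^n$
is a component of the reduction of the graph of $g^n$.

\begin{lemm}\label{tree} After passing to an iterate, there is a repelling fixed
point $x_0\in W_0\cap V$ of $g$ such that for all large $p$ and all $n$ the set
$\TT_n=\Sigma_n(\bar x_0)\subset\bar W_0(\bar\F_p)$ has at least $\delta^n/2$
elements. The union of the $\TT_n$ is Zariski dense in $\bar W_0$.
\end{lemm}

{\it Proof:} Take a hypersurface of degree $T$ containing $W_0\setminus V$ but not
$W_0$, and choose $n_0$ with
$\sum_{n>n_0}T\deg_{s-1}(g^n)\delta^{-n}<1/2$.

Apply Theorem \ref{repelling} on a smooth model of $W_0$. The repelling points of
period dividing $n$ on a fixed prime divisor are isolated in the intersection of
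the diagonal with the graph of $g^n$ over that divisor. So there are
$O(\max_{i<s}\deg_i(g^n))=o(\delta^n/n)$ of them. Hence some repelling cycle avoids
any given proper closed subset. Choose a point $x_0$ on a repelling cycle
contained in $V$, general enough to have $|\Sigma_{n_0}(x_0)|=\delta^{n_0}$. It is
algebraic, being an isolated periodic point.

For large $p$ we have $|\TT_{n_0}|=\delta^{n_0}$. Each point of $\TT_{n-1}$ has
$\delta$ preimages. Those which do not belong to $\TT_n$ lie on the reduction of
our hypersurface, so Lemma \ref{bezout} gives
$|\TT_n|\geq\delta|\TT_{n-1}|-T\deg_{s-1}(g^n)$. Thus $|\TT_n|\geq\delta^n/2$, and
density follows from the same lemma. Finally pass to an iterate fixing $x_0$.

\medskip

For large $p$, the variety $V$ has a smooth model $\VV$ over $\OO$ on which $f$ is
\'etale and in which the closure of $W_0\cap V$ is smooth. Let $I$ be the ideal of
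this closure. Choose \'etale coordinates $z=(z_1,\dots,z_s)$,
$u=(u_1,\dots,u_{d-s})$ near $\bar x_0$, defined over $K$ and vanishing at $x_0$,
with $I=(u)$. We write $\VV[I/p^k]$ for the scheme obtained by adjoining $I/p^k$ to
the structure sheaf. It has coordinates $(z,u/p^k)$, and its special fiber is the
normal bundle of $\bar W_0\cap\bar V$.

Call a $\VV$-scheme {\it equivariant} if it is identified with its pull-back by
$f$ over $\VV\cap f^{-1}\VV$. Closures of full subvarieties are equivariant, and so
is everything built from them by operations commuting with \'etale base change.
An equivariant scheme is the same, \'etale locally, above $\bar x_0$ and above each
point of each $\TT_n$. By Lemma \ref{tree}, this gives:

\smallskip

\noindent $(*)$ {\it If an equivariant scheme of finite type over
$\bar W_0\cap\bar V$ has dimension at most $s$, its fiber over $\bar x_0$ is finite.
If it has dimension less than $s$, this fiber is empty.}

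\begin{prop}\label{normal} The action of $f$ on the normal space to $W_0$ at $x_0$
has finite order.
\end{prop}

{\it Proof:} Fix a large $p$. On the polydisc $|z|,|u|\leq|p|$, some iterate of $f$
is the time one map of an analytic vector field $\theta$, by \cite{P}. This field
is tangent to all full subvarieties. Up to terms of order two, its components are
$$\theta_z=\Lambda z+Bu,\qquad \theta_u=\Lambda'u.$$
The matrix $\Lambda$ is invertible, since no multiplier of $g$ at $x_0$ is a root of
unity. We must show that $\Lambda'=0$. If not, take a basis vector $e$ with
$|\Lambda'e|=\|\Lambda'\|>0$. For large $k$, take $x\in\GG\cap\VV(\OO)$ reducing to
$\bar x_0$ with $u(x)\equiv p^ke\pmod{p^{k+1}}$.

Pull back to $\VV[I/p^k]$ the Grassmann bundle of $s$-planes tangent to $\VV$. In
it, let ${\cal N}$ be the closure of the set of pairs $(w,T_wW_x)$, with $w$ a
smooth point of $W_x$. This scheme is equivariant and flat over $\OO$ of relative
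dimension $s$. Consider its complete local ring at the reduction of $(x,T_xW_x)$,
and call $\bar\Pi$ the reduction of $T_xW_x$. By $(*)$, $(p,z)$ is a system of
parameters of this ring, which is therefore a finite extension of $\OO[[z]]$. So
for every value of $z$ with $|z|<1$, there is a point $(w,\Pi)$ of ${\cal N}$, over
a finite extension of $\OO$, such that $w=(z,p^ke')$, $|e'-e|<1$ and $\Pi$ reduces
to $\bar\Pi$. When $|z|\leq|p|$ we have $\theta(w)\in\Pi$.

First take $z=p^j\Lambda^{-1}b$, where $b$ is a basis vector and $1\ll j\ll k$. Then
$p^{-j}\theta(w)$ reduces to $(b,0)$. Hence $\bar\Pi$ is the plane $du=0$, and
$|\theta_u(w)|\leq|\theta_z(w)|$ at all the points $w$ above with $|z|\leq|p|$.

For large $k$, the functions $z+\Lambda^{-1}Bu$ are congruent to $z$ modulo $p$ on
$\VV[I/p^k]$, so we may prescribe their values instead of those of $z$. Take $w$
where they vanish. Then $|w|=O(|p|^k)$ and $|\theta_z(w)|=O(|p|^{2k})$, whereas
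$|\theta_u(w)|=|p|^k\|\Lambda'\|$. This is a contradiction for large $k$.

\medskip

Pass to an iterate acting trivially on this normal space. We now fix, for the rest
of the proof, a large prime $p$ such that no multiplier of $g$ at $x_0$ reduces to
$1$. Let $\xi$ be the generic point of $\bar W_0$ and $E$ its residue field. Put
$$D=\{x\in\VV(\OO):\ x\equiv x_0\!\!\pmod{p^2}\}.$$
For $x\in D$, each point of $\TT_n$ lifts to a unique $y\in\VV(\OO)$ with
$f^n(y)=x$. Denote the set of these lifts by $\Sigma_n'(x)$. The next proposition
uses N\'eron's smoothening process (\cite{BLR}, Chapter 3).

\begin{prop}\label{neron} Let $x\in\GG\cap D$. To each $y\in\Sigma'_n(x)$, $n\geq0$,
one can attach a discrete valuation $v_y$ of the function field of $W_x$ over
$\OO[1/p]$, centered at $\xi$, so that:

(1) $p$ is a uniformizer, $v_y(u_i)\geq2$ for all $i$, and the residue field is
finite and separable over $E$;

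(2) $v_y\circ f^{n*}=v_x$;

(3) if a function $\varphi$ on $\VV$ is regular at $\bar y$ and
$v_y(\varphi|_{W_x})\geq k$, then $\varphi(y)\in p^k\OO$.
\end{prop}

{\it Proof:} Put $S_{-1}=\bar W_0\cap\bar V$ and $\YY_0=\VV[I/p^2]$. Inductively,
let $S_k$ be the reduced special fiber of the closure of $W_x$ in $\YY_k$, and let
$\YY_{k+1}=\YY_k[I_{S_k}/p]$. All these schemes are equivariant, and $S_k$ has pure
dimension $s$. By $(*)$, it has finitely many points above $\bar x_0$ and is smooth
at each of them. We claim that above $\bar x_0$:

\smallskip

(a) $\YY_k$ is smooth, and its special fiber is an affine bundle over $S_{k-1}$
whose fibers are fixed pointwise by $f^{p^k}$;

(b) the map $S_k\to S_{k-1}$ is \'etale.

\smallskip

\noindent For $k=0$, (a) holds because the normal action is trivial. Assume (a)
for $k$ and (b) for the smaller indices, and let $t\in S_k$ lie above $\bar x_0$.
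The map $f^{p^k}$ has finite order on each infinitesimal neighbourhood of $t$ in
$S_k$, and the prime-to-$p$ part of this order is that of its differential. Its
prime-to-$p$ parts therefore define an automorphism $\omega$ of the completion of
$S_k$ at $t$, of finite order prime to $p$, and hence linearizable. The same holds,
compatibly, on $S_{k-1}$. There $\omega$ has an isolated fixed point, by our choice
of $p$. If $S_k$ had a non-zero vertical tangent vector at $t$, then $\omega$ would
fix it by (a), and so would fix a formal curve in $S_k$ pointwise. This curve would
lie above $\bar x_0$, which is impossible. This proves (b).

By (b), the normal space to $S_k$ in the special fiber at $t$ is the vertical
space, on which $f^{p^k}$ acts trivially. The scheme $\YY_{k+1}$ is smooth above
$t$, and its fiber over $t$ is a torsor under this space. So $f^{p^k}$ acts on that
fiber by a translation, and $f^{p^{k+1}}$ acts trivially. This is (a) for $k+1$.

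The point $y$ lifts to every $\YY_k$, and its reduction lies on a single component
of $S_k$. Let $R_k$ be the local ring of the closure of $W_x$ at the generic point
of this component. By (b) and equivariance, $R_{k+1}$ dominates $R_k$, with a
separable residue extension. The maximal ideal of $R_k$ is contained in
$pR_{k+1}$. By the Krull--Akizuki theorem, $\bigcup R_k$ is a discrete valuation
ring with uniformizer $p$, whose residue field is finite over $E$. This defines
$v_y$ and gives (1), while (2) follows from equivariance.

For (3), suppose that $j<k$ and that $\varphi/p^j$ is regular on $\YY_j$ at the
reduction of $y$. It vanishes on $S_j$ near that point, so $\varphi/p^{j+1}$ is
regular on $\YY_{j+1}$ at the reduction of $y$. We conclude by induction.

\begin{prop}\label{bounded} The degree over $E$ of the residue field of $v_y$ is
bounded independently of $x$, $n$ and $y$. The valuation $v_y$ is periodic under
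$f^*$, and is the same for all $y\in\Sigma'_n(x)$.
\end{prop}

{\it Proof:} Let $A$ be the completed maximal unramified extension of
$\OO[z]_{(p)}$. Its residue field is $E^{sep}$, and
$\Gamma={\rm Gal}(E^{sep}/E)$ acts on it. A vector $a\in(p^2A)^{d-s}$ defines an
$A$-point of $\VV$ reducing to $\xi$, namely the one with coordinates $(z,a)$. Call
$a$ a {\it sheet} of $W_x$ if this point lies on $W_x$. There are finitely many
sheets, and $\Gamma$ permutes them. Each sheet embeds the function field of $W_x$
in $A[1/p]$, and so defines a valuation. By Proposition \ref{neron} (1), every $v_y$
arises in this way, and the degree of its residue field is the size of the
$\Gamma$-orbit of the sheet.

Extend $\bar g^*:E\to E$ to an automorphism $\sigma$ of $E^{sep}$. Write
$(F(a),G(a))$ for the coordinates of $f(z,a)$. These are power series in $a$ over
$A$, and $G(a)=Ja+\dots$ with $J$ invertible. There is a unique
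$\OO$-automorphism $\sigma_a$ of $A$ which lifts $\sigma$ and sends $z$ to $F(a)$.
The map $\Phi(a)=\sigma_a^{-1}(G(a))$ takes sheets to sheets, and acts on their
valuations by $v\mapsto v\circ f^*$. If $a'\equiv a\pmod{p^j}$, then
$\sigma_{a'}\equiv\sigma_a\pmod{p^j}$. Since $a,a'\equiv0\pmod{p^2}$, it follows that
\begin{equation}\label{linear}
\Phi(a')-\Phi(a)\equiv\Psi(a'-a)\pmod{p^{j+2}},
\qquad\mbox{where }\Psi(b)=\sigma_0^{-1}(Jb).
\end{equation}
So $\Phi$ is an isometry and permutes the sheets. Hence $f^*$ permutes their
valuations. With Proposition \ref{neron} (2), this gives the second assertion.

Next, every $\sigma$-periodic element $\alpha\in E^{sep}$ is constant. Indeed, if
$\sigma^l\alpha=\alpha$, then $\bar g^l$ lifts to a separable map of degree
$\delta^l$ on the cover of $\bar W_0$ with function field $E(\alpha)$, and this lift
preserves $\alpha$. If $\alpha$ were not constant, the images of its level sets would
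be hypersurfaces of bounded degree containing a fixed positive proportion of a
general fiber of $\bar g^{ln}$, for every $n$. This contradicts Lemma \ref{bezout}.

It follows, by considering a shortest linear relation, that $\Psi$-periodic vectors
in $(E^{sep})^{d-s}$ which are independent over $\bar\F_p$ are independent over
$E^{sep}$. So the $\Psi$-periodic vectors in $(A/p^2)^{d-s}$ form an $\OO$-module of
length at most $2(d-s)$. They are all fixed by some open subgroup
$\Gamma_1\subset\Gamma$, which does not depend on $x$.

We claim that $\Gamma_1$ fixes every sheet. Suppose that $\gamma\in\Gamma_1$ moves a
sheet $a$. Replacing $\gamma$ by a power, we may assume that the $\gamma$-orbit of $a$
has prime length $\ell$. Write $\gamma a-a=p^jb$ with $b$ not divisible by $p$. By
(\ref{linear}), $b$ is $\Psi$-periodic modulo $p^2$, so $\gamma b\equiv b\pmod{p^2}$.
Then $0=b+\gamma b+\dots+\gamma^{\ell-1}b\equiv\ell b\pmod{p^2}$, which is absurd.
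Thus $[\Gamma:\Gamma_1]$ is the required bound.

\medskip

Let $M_T$ be the module of forms of degree $T\geq1$ over $\OO$. We evaluate forms
on primitive homogeneous coordinates. From here on, $C$ denotes constants which
depend only on the data fixed so far.

\begin{prop}\label{generators} For all $x\in D$ and all $n,T,k$, the image of the
evaluation map $M_T\to(\OO/p^{k+1})^{\Sigma'_n(x)}$ is generated by at most
$C(T+k)^s$ elements.
\end{prop}

{\it Proof:} The statement depends only on $x$ modulo $p^{k+1}$, so we may assume
$x\in\GG$. Let $v$ be the common valuation of the points of $\Sigma'_n(x)$, and $E_v$
its residue field. Choose a homogeneous coordinate $X_0$ not vanishing on
$\bar W_0$, and put $v(P)=v(P/X_0^T)$. By Proposition \ref{neron} (3), our module is a
quotient of $M_T/\{P:v(P)>k\}$. The number of generators of the latter is the
dimension of its $p$-torsion, which is the space $H\subset E_v$ of residues of the
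functions $P/(p^kX_0^T)$ with $v(P)\geq k$.

Let $\Delta$ be the smallest effective divisor bounding the poles of $H$ on the
normalization of $\bar W_0$ in $E_v$. It is enough to show that
$\Delta\cdot L^{s-1}\leq C(T+k)$. Indeed, a non-zero element of $H$ then vanishes to
order at most $C(T+k)$ at a fixed general point, and this bounds $\dim H$.

Let $E'$ be the perfect closure of $E_v$, and write $[\,\cdot\,]$ for Teichm\"uller
representatives. Sending $z$ to $[\bar z]$ embeds the valuation ring of $v$ in
$\Witt(E')$. This gives a $\Witt(E')$-point $\phi$ of $W_x$ which induces $v$. Let $m$
be a large multiple of the period of $v$. Then $f^m(\phi)$ also induces $v$, with the
residue field embedded by the endomorphism $\tau=f^{m*}$ of $E_v$, of degree
$\delta^m$.

Take a normal projective model $Y$ of $E_v$ on which the maps to $\bar W_0$ given by
$\bar g^i$, $0\leq i\leq m$, are regular, and let $L_i$ be the pull-backs of $L$. Fix
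forms over $\OO$, of degree $e$ say, which define $f$ and do not all vanish on
$\bar W_0$. Their pull-backs by $\bar g^i$, $i<m$, have a fixed divisor
$B_i\sim eL_i-L_{i+1}$.

For a prime divisor $Z$ of $Y$ and $\rho\geq0$, the set
$$A_\rho=\Big\{\sum_{j\leq k}p^j[a_j]:\ \ord_Z(a_j)\geq-j\rho\Big\}$$
is an $\OO$-subalgebra of $\Witt(E')/p^{k+1}$, because the Witt addition laws are
homogeneous. Say that a point has {\it slope at most $\rho$} along $Z$ if, modulo
$p^{k+1}$, it has homogeneous coordinates in $A_\rho$ one of which reduces to a unit
along $Z$. The coordinates of $\phi$ involve finitely many Teichm\"uller coefficients
modulo $p^{k+1}$. So $\phi$ has slope at most $\ord_Z(B)$, where $B$ is the pull-back
of an effective divisor in $|bL|$ bounding their poles; here $b$ does not depend on
$m$. If $f^i(\phi)$ has slope at most $\rho$, then $f^{i+1}(\phi)$ has slope at most
$\rho+\ord_Z(B_i)$: evaluate the forms defining $f$, and divide by the Teichm\"uller
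representative of a reduction of least order. Hence $f^m(\phi)$ has slope at most
$\ord_Z(B+\sum_{i<m}B_i)$ along every $Z$.

Evaluating the forms $P$ at $f^m(\phi)$, we see that the poles of $\tau(H)$ are bounded
by an effective divisor of class $TL_m+k(B+\sum_{i<m}B_i)$. Intersect with
$L_m^{s-1}$. By the projection formula,
$$\frac{\Delta\cdot L^{s-1}}{[E_v:E]}\leq T\deg W_0
+kb\,\frac{\deg_{s-1}(g^m)}{\delta^m}
+ke\sum_{j=1}^m\frac{\deg_{s-1}(g^j)}{\delta^j}.$$
Now let $m\to\infty$. Since $\lambda_{s-1}(g)<\delta$, the series converges, and the
middle term, which is the only one on the right depending on $v$, tends to zero.
Proposition \ref{bounded} finishes the proof.

\medskip

Comparing this $p$-adic estimate with the height estimate (\ref{heights}), we get a
geometric statement.

\begin{prop}\label{fibers} For all $n,T\geq1$, a general fiber of $f^n$ imposes at
most $Cn(T\eta^n)^s$ conditions on forms of degree $T$.
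\end{prop}

{\it Proof:} Let $\zeta$ be a $d$-tuple of roots of unity of order prime to $p$. For
each conjugate $\zeta'$ of $\zeta$, one point of $D$ has coordinates $p^2\zeta'$. The map
$(z,u)$ is generically finite. So we get a constant $\kappa>0$ and a Zariski dense set
of algebraic points $x$ of bounded height, each having a proportion at least
$6\kappa$ of its $K$-conjugates in $D$.

Fix such an $x$, with $q$ conjugates. Let $\Sigma$ be the union of the sets
$\Sigma_n(x')$ over these conjugates $x'$; it has at most $q\delta^n$ points. Call a
point of $\Sigma$ {\it near} if it lies in $\Sigma'_n(x')$ for some $x'\in D$. By Lemma
\ref{tree}, there are at least $3\kappa q\delta^n$ near points. Discard the Galois
orbits in which the proportion of near points is less than $\kappa$. Discard also the
points of height greater than $C\eta^n$; for a suitable $C$ there are at most
$\kappa q\delta^n$ of them, by (\ref{heights}). At least $\kappa q\delta^n$ points remain.
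So the set $\Sigma''$ of remaining points above $x$ has at least $\kappa\delta^n$
elements.

Let $k\geq1$, and let $R$ be the least integer such that $\kappa R/4$ exceeds the bound
of Proposition \ref{generators}. Suppose that $\det(P_i(y_j))\neq0$ for some monomials
$P_1,\dots,P_R$ of degree $T$ and some $y_1,\dots,y_R\in\Sigma''$. For a proportion at
least $\kappa/2$ of the Galois automorphisms $\gamma$, at least $\kappa R/2$ of the points
$\gamma y_j$ are near. They all lie above $\gamma x$. By Proposition \ref{generators} and
the theory of elementary divisors, the maximal minors of the corresponding columns
have $p$-adic valuation at least $\kappa Rk/4$. So does the whole conjugate
determinant, computed in primitive coordinates. The product formula gives
$$Rk\leq C\Big(T\sum_jh(y_j)+\log R!\Big),\qquad\mbox{hence}\qquad
k\leq C\big(T\eta^n+\log(T+k)\big).$$
This fails when $k$ is a large constant multiple of $T\eta^n$, rounded up. For that
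$k$ all such determinants vanish, so $\Sigma''$ imposes at most $C(T\eta^n)^s$
conditions.

Where $f^n$ is finite \'etale, the existence of such a subset in a fiber is a closed
condition. Our points $x$ are Zariski dense, so the geometric generic fiber of $f^n$
has such a subset as well. The Galois group acts transitively on this fiber. Hence
some conjugate of the subset covers a proportion at least $\kappa$ of any given part of
the fiber, and $O(n)$ conjugates cover all of it.

\medskip

We can now prove the result stated at the start. Hypothesis (H) and the
restrictions on $\delta$ and $s$ are no longer in force.

\begin{theo}\label{main} Let $f$ be a dominant rational self-map of a variety $X$
over a number field, and let $V\subset X$ be a dense open set. There is a point of
$X(\bar\Q)$ whose orbit is well defined, stays in $V$, and has Zariski closure of
dimension at least $\min(r,s+1)$. If $\delta\geq2$, one can also require that, for some
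$N$, the closure of its $f^N$-orbit be full for $f^N$.
\end{theo}

{\it Proof:} The statement is birational, so we may take $X$ smooth and projective.
For $\delta=1$ it is the theorem of \cite{A}, whose points lie in the neighbourhood of
Theorem \ref{nbhd}. Let $\delta\geq2$. If $s=d$, Proposition \ref{full} and Lemma
\ref{hilbert} suffice. If (H) fails, we have a full orbit closure of dimension greater
than $s$. So assume (H). Since the points of $\GG$ have orbit closures of dimension
$s$, it remains to prove that $r\leq s$.

Put $T_n=\lceil\eta^{dn}\rceil$. By (\ref{heights}) and because $1\leq s<d$, there is an
$n_0$ such that for $n\geq n_0$
$$T_nT_{n+1}^{d-s}\deg_{s-1}(f^n)<\delta^n,\qquad
Cn(T_n\eta^n)^s<\binom{T_n+s+1}{s+1},$$
with $C$ as in Proposition \ref{fibers}. Let $x\in\GG$ and $W=W_x$. We claim that for
every $n\geq n_0$, the variety $W$ is a component of the zero set in $X$ of some forms
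of degree $T_n$. This is clear for very large $n$, and we use descending induction.

Assume the claim for $n+1$. By the first inequality and both parts of Lemma
\ref{bezout}, a form of degree $T_n$ which vanishes on a general fiber of $f^n|_W$
vanishes on $W$. That fiber consists of $\delta^n$ points at which $f^n$ is \'etale, so it
is a limit of general fibers of $f^n$. By Proposition \ref{fibers} and the second
inequality, $W$ therefore imposes fewer than $\binom{T_n+s+1}{s+1}$ conditions on forms
of degree $T_n$. Any variety of dimension $s+1$ imposes at least that many. So the
forms of degree $T_n$ vanishing on $W$ have a zero set of dimension $s$, and the claim
holds for $n$.

Taking $n=n_0$, we see that the varieties $W_x$, $x\in\GG$, have bounded degree. So the
orbit of each $x\in\GG$ imposes at most $CT^s$ conditions on forms of degree $T$, for
every $T$. This means that certain minors of the matrix $(P(f^j(x)))_{P,j}$ vanish. As
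$\GG$ is Zariski dense, they vanish identically, and the same bound holds for the
orbit of a very general complex point. Hence $r\leq s$.

\begin{coro}\label{two} If $\lambda_1>1$ and $r\geq2$, some algebraic point has an orbit
closure of dimension at least two.
\end{coro}

{\it Proof:} If $\delta\geq2$, then $s\geq1$ and Theorem \ref{main} applies. The birational
case is due to \cite{MX}: by their Theorem 1.2, heights grow exponentially along some
orbit, and this cannot happen for a birational map of a finite union of curves.

\begin{coro}\label{dense} Let $d\geq3$ and $\lambda_{d-3}<\lambda_d$. If $f$ has no
non-constant invariant rational function, then some point of $X(\bar\Q)$ has a well
defined and Zariski dense orbit.
\end{coro}

{\it Proof:} We have $r=d$ and $\delta\geq2$, and log-concavity gives $s\geq d-2$. Let $V$ be
a dense open set on which $f$ is \'etale. By \cite{C} and \cite{BMT}, Theorem 1.2, only
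finitely many hypersurfaces $H$, possibly reducible, satisfy $f^{-1}(H)=H$ on $V$. Remove
them from $V$ and apply Theorem \ref{main}. We get an orbit closure for some $f^N$ which
is full and has dimension at least $d-1$. If it were a hypersurface, the union of its
images under $f$ would be one of the removed $H$. So it is the whole of $X$.

\end{document}
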